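\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Desingularization without symmetry]{Construction of Embedded Self-Similar and Minimal Surfaces by Desingularization without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nondegenerate closed minimal surface in a three-manifold, immersed with transverse double curves, is a limit of embedded minimal surfaces obtained by inserting Scherk handles along these curves. The same holds for self-similar surfaces of the mean curvature flow with conical ends. No symmetry is assumed. We obtain complete embedded self-similar surfaces that are invariant under no rotation. We also show that a generic metric of positive Ricci curvature has a sequence of connected embedded minimal surfaces which equidistributes without averaging.
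\end{abstract}

\maketitle

\section{Introduction}

A surface in $\R^3$ shrinks homothetically under mean curvature flow if
\begin{equation}\label{eq:shrinker}
\mathbf H+X^\perp=0,
\end{equation}
that is, if it is minimal for the metric $e^{-|X|^2/2}\delta$. Nguyen \cite{N1,N2,N3} and Kapouleas, Kleene and M\o ller \cite{KKM} found complete embedded examples by desingularization. They start from a sphere and a plane, and put a long chain of handles, modelled on Scherk's singly periodic surface, in place of the circle of intersection.

These constructions impose a symmetry group whose order grows with the number of handles. So do those of Kapouleas \cite{K97}, M\o ller \cite{Mo} and Kapouleas and Wiygul \cite{KW}, while Traizet \cite{Tr} imposes periodicity. The group reduces the analysis to boundedly many handles. It has also been used away from the handles: in \cite{N2} it supplies the maximum principle on the exterior of a disk. The other constructions of embedded self-similar surfaces that we know of, such as \cite{Ket,BNS,Pa}, produce symmetric surfaces as well.

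The question behind this work is whether arbitrary intersecting solutions can be desingularized. For compact minimal surfaces, Kapouleas announced a positive answer and outlined an approach in \cite{K05,K11}. He assumes that the surface is nondegenerate, and that so are the Dirichlet problems on the pieces into which the double curves cut it. To our knowledge a complete proof has not appeared. In this article we prove the general theorem for closed surfaces, by a different method and without the second assumption. We also allow Killing fields and conical self-similar ends.

\subsection{Main results}
We work in one of two settings.
\begin{enumerate}
\item[(A)] $(N,g)$ is an orientable Riemannian three-manifold and $S$ is a closed immersed minimal surface.
\item[(B)] $(N,g)=(\R^3,e^{-|X|^2/2}\delta)$ and $S$ is a properly immersed solution of \eqref{eq:shrinker}. Outside a compact set, $S$ is empty or is embedded and smoothly asymptotic to a cone with smooth embedded link.
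\end{enumerate}
The surface $S$ may be disconnected. We call it \emph{nondegenerate} if each Jacobi field on $S$ is the normal part of a Killing field of $N$. In (B) this is asked only of Jacobi fields of at most linear Euclidean growth.

We say that $S$ \emph{has double curves} $\Gamma_1,\dots,\Gamma_k$ if its self-intersection set is the disjoint union $\Gamma$ of these closed curves, exactly two sheets cross transversally along each, and going around $\Gamma_j$ does not exchange the sheets. The last condition is automatic if $S$ is orientable or is a union of embedded surfaces. Let $s$ be arclength on $\Gamma$, and let $2\alpha(s)\in(0,\pi)$ be the angle between the sheets. We write $\Sigma_\alpha$ for one period of Scherk's surface \eqref{eq:scherk}, $\nu_3$ for the component of its normal along the axis, and
\[
I(\alpha)=\int_{\Sigma_\alpha}\nu_3^2>0 .
\]

\begin{theorem}\label{thm:main}
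Let $S$ be nondegenerate with double curves $\Gamma_1,\dots,\Gamma_k$, and let $Q\ge1$. For all large $m$ and all integers $m_1,\dots,m_k\in[m,Qm]$, there is a properly embedded minimal surface $M\subset N$ of Euler characteristic $\chi(S)-2\sum m_j$ with the following properties.

As $m\to\infty$, $M$ converges to $S$ as a varifold, and smoothly away from $\Gamma$. Along $\Gamma_j$ it consists of $m_j$ periods of a slowly varying Scherk surface, of angle $\alpha(s)+o(1)$ and period
\[
\frac{1+o(1)}{m_j\sqrt{I(\alpha(s))}}\int_{\Gamma_j}\sqrt{I(\alpha)}\,ds .
\]
In case {\rm(A)}, $M$ is closed. In case {\rm(B)}, its ends are asymptotically conical graphs over those of $S$.
\end{theorem}

The union of a sphere and a plane satisfies the hypotheses, so Theorem \ref{thm:main} gives a new construction of surfaces of the type found in \cite{N3,KKM}. The output can be desingularized again, and this gives examples of a different kind.

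\begin{theorem}\label{thm:asym}
There is $c>0$ such that for every large $\mathsf g$ there are at least $c\,\mathsf g^2$ pairwise noncongruent complete embedded self-similar surfaces in $\R^3$ of genus $\mathsf g$, with one conical end and entropy less than $4$, none of which is preserved by an orientation-preserving isometry other than the identity.
\end{theorem}

For generic metrics the construction can be repeated indefinitely. Triple points and multiplicities are then no obstacle.

\begin{theorem}\label{thm:generic}
Let $N$ be a closed orientable three-manifold. The following hold for a residual set of smooth metrics.
\begin{enumerate}
\item Let $S_1,\dots,S_l$, $l\geq2$, be distinct connected closed embedded minimal surfaces with connected union, and let $n_1,\dots,n_l$ be positive integers. Then $\sum n_iS_i$ is a varifold limit of connected embedded minimal surfaces.
\item If the Ricci curvature is positive, there are connected closed embedded minimal surfaces $M_i$ such that, for all $f\in C^0(N)$,
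\[
\frac1{|M_i|}\int_{M_i}f\longrightarrow\frac1{|N|}\int_Nf .
\]
\end{enumerate}
\end{theorem}

Marques, Neves and Song \cite{MNS} proved equidistribution for averages over many minimal surfaces. In part (2) no average is taken.

The main difficulty in Theorem \ref{thm:main} is that the handles can slide along $\Gamma$ almost freely, so the Jacobi operator has many small eigenvalues. We first solve the equation to all orders in $1/m$. The obstruction caused by sliding is the derivative of a flux, as in Whitham's modulation theory \cite{Wh}, and making this flux constant determines the size of the handles. Sliding all the handles on one curve together then gives a Jacobi field up to a negligible error. Its Wronskian with any other solution is almost constant along $\Gamma$. This fact and a Liouville theorem on Scherk's surface bound the inverse of the Jacobi operator by a power of $m$, modulo finitely many directions. These directions are removed by minimizing area over a torus.

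The pairing of high order approximations with polynomial bounds on the inverse is familiar from concentration problems \cite{MM,MMP}. The Liouville theorem uses an argument of Montiel and Ros \cite{MR}.

\section{Definitions}\label{sec:def}

\subsection{Graphs and norms}
Let $\nu$ be a unit normal for $g$, and put $A=\nabla\nu$, $H=\operatorname{tr}A$ and $J=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$. A normal variation $u\nu$ changes the area by $\int Hu$ and changes $H$ by $-Ju$. On a one-sided surface, functions are understood to be sections of the normal bundle. Graphs are taken along geodesics in (A) and along straight lines in (B). On compact sets, $\|\cdot\|_2$ and $\|\cdot\|_0$ are the $C^{2,1/2}$ and $C^{0,1/2}$ norms.

On the ends in case (B) we use Euclidean normalizations. There $u$ is the Euclidean height of a graph, $H$ stands for $\operatorname{div}\nu-X\cdot\nu$, and
\[
J=\Delta-X\cdot\nabla+|A|^2+1 .
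\]
The two normalizations differ by positive factors, which we interpolate on a fixed compact set far from $\Gamma$. The surfaces $\sqrt{-2t}\,S\cap\{1\le|X|\le2\}$ form a mean curvature flow that is smooth up to $t=0$. On this flow, for small $|t|$, we put
\[
\hat u=\sqrt{-2t}\,u\bigl(X/\sqrt{-2t}\bigr),\qquad \hat E=E\bigl(X/\sqrt{-2t}\bigr)/\sqrt{-2t}.
\]
We add to $\|u\|_2$ the parabolic $C^{2,1/2}$ norm of $\hat u$, and to $\|E\|_0$ the parabolic $C^{0,1/2}$ norm of $\hat E$. Related spaces are used in \cite{KKM,CS}.

The equation $H=0$ for the graph of $u$ is mean curvature flow for the graph of $\hat u$. Hence $u\mapsto H$ is smooth near $0$ in these norms, and $Ju=E$ is a uniformly parabolic equation for $\hat u$.

Far out we have $J(|X|-1)\le-\frac12$ and $J|X|^2<0$. The maximum principle and interior parabolic estimates therefore give, for a large fixed compact part $S_0$ of $S$ and for $u$ of linear growth,
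\begin{equation}\label{eq:schauder}
\|u\|_2\le C\bigl(\|Ju\|_0+\sup_{S_0}|u|\bigr).
\end{equation}
The part of this estimate that concerns the ends holds uniformly on nearby ends. After we subtract a large compactly supported potential, $J$ has a positive strict supersolution equal to $|X|-1$ far out, and so is invertible. Thus $J$ is Fredholm of index zero, and by symmetry its range is the orthogonal complement of its kernel. In case (A) all this is standard, with $S_0=S$.

\subsection{The problem on $S$}
Fix a smooth $\beta\ge0$ with compact support in $S\setminus\Gamma$, not identically zero on any component of $S$. Let
\[
\K=\{\beta\ip K\nu: K\text{ a Killing field}\}.
\]
By nondegeneracy and unique continuation, $\K$ is dual to $\ker J$. So for every $E$ there are unique $u\perp\K$ and $\lambda\in\K$ with $Ju=E+\lambda$. A function on $S$ is \emph{piecewise smooth} if it is smooth up to $\Gamma$ from each side, on each sheet.

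\begin{lemma}\label{lem:outer}
Let $E$ be piecewise smooth, with finite norm on the ends. There are a unique piecewise smooth $U\perp\K$, with finite norm on the ends, and a unique $\lambda\in\K$, such that $JU=E+\lambda$ off $\Gamma$ and such that $U$ and its conormal derivative have prescribed smooth jumps across $\Gamma$ on each sheet.
\end{lemma}

\begin{proof}
By Borel's lemma there is a piecewise smooth $U'$, supported near $\Gamma$, with the given jumps and with $E-JU'$ smooth across $\Gamma$. Solve for $U-U'$.
\end{proof}

\subsection{Scherk's surface}
Write $y=(y',y_3)\in\R^2\times\R$. For $0<\alpha<\pi/2$, let $\tilde\Sigma_\alpha$ be the minimal surface
\begin{equation}\label{eq:scherk}
\cos^2\alpha\,\cosh\frac{y_1}{\cos\alpha}-\sin^2\alpha\,\cosh\frac{y_2}{\sin\alpha}=\cos y_3 ,
\end{equation}
and let $\Sigma_\alpha$ be its quotient by the translation $T$ through $(0,0,2\pi)$. It is symmetric in the three coordinate planes. Its Gauss map is a conformal diffeomorphism from $\Sigma_\alpha$ onto $S^2$ minus four points of the equator. Each piece $\Omega_l=\tilde\Sigma_\alpha\cap\{l\pi<y_3<(l+1)\pi\}$ is mapped onto an open hemisphere.

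Let $e$ be one of the vectors $(\cos\alpha,\pm\sin\alpha)$, let $n\perp e$ be a unit vector, and write $y'=Re+\eta n$. For each $e$ there are two wings, on which $\eta=b_\pm+O(e^{-|R|})$ as $R\to\pm\infty$. We call them \emph{opposite}.

Let $\Cl$ be the class of smooth functions on $\Sigma_\alpha$ that are, on each wing, a polynomial in $R$ plus a remainder which is $O(e^{-\kappa|R|})$ for every $\kappa<1$, together with all its derivatives. When $\alpha=\alpha(s)$, we require the same of all derivatives in $s$. The \emph{slope} of $u\in\Cl$ on a wing is the derivative at $R=0$ of the polynomial part of $u/(\nu\cdot n)$.

Rotating about the axis and varying $\alpha$ give two Jacobi fields in $\Cl$. Their combinations have equal slopes on opposite wings, and the two common values are arbitrary. We call these combinations \emph{tilts}.

\section{The Linear Operator on Scherk's Surface}\label{sec:scherk}

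In this section $J=\Delta+|A|^2$. Under the Gauss map it becomes $\frac12|A|^2(\Delta_{S^2}+2)$.

\begin{lemma}\label{lem:inner}
If $F\in\Cl$ and $\int_{\Sigma_\alpha}F\nu_3=0$, then $Ju=F$ has a solution $u\in\Cl$. It can be chosen to depend smoothly on parameters.
\end{lemma}

\begin{proof}
Integrating the polynomial parts twice, we reduce to the case where $F$ decays. Since $\nu_3$ decays, this preserves the orthogonality. Next we subtract $J$ of two functions, each linear on one of two adjacent wings and zero on the others. By Green's formula we can arrange in this way that $F\perp\nu_1,\nu_2$.

Now $F/|A|^2$ lies in $L^p(S^2)$ for all $p<2$ and is orthogonal to the kernel of $\Delta_{S^2}+2$. Hence there is a solution in $W^{2,p}(S^2)$ for all $p<2$. It is H\"older continuous with every exponent $\kappa<1$, so on each wing it is a constant plus $O(e^{-\kappa|R|})$. Interior estimates bound its derivatives. On H\"older spaces of functions with these asymptotics, $J$ is a smooth family of Fredholm operators with three-dimensional kernel. This gives smooth dependence locally, and we patch with a partition of unity in the parameter.
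\end{proof}

\begin{lemma}[Liouville theorem]\label{lem:liouville}
Let $Jw=0$ on $\tilde\Sigma_\alpha$, and suppose that for some $c>0$
\[
|w|\le C(1+|y|)^{1/2}+C(1+|y_3|)e^{-c|y'|}.
\]
Then $w=a\cdot\nu+b\,y\cdot\nu$ for some $a\in\R^3$ and $b\in\R$.
\end{lemma}

\begin{proof}
\emph{Step 1: Quasiperiodic fields.}
For $\xi\notin\Z$, consider $J$ on functions with $v\circ T=e^{2\pi i\xi}v$ that are square integrable over a period. It is self-adjoint and Fredholm, because the Laplacian on each wing has a spectral gap. We claim that it is injective.

Let $v\ne0$ be in the kernel; then $v$ decays exponentially. Let $v_0,v_1$ be the quasiperiodic extensions of $\nu_3\mathbf 1_{\Omega_0}$ and $\nu_3\mathbf 1_{\Omega_1}$. The quadratic form of $J$ vanishes on the span of $v,v_0,v_1$. No nonzero combination of $v_0,v_1$ is $C^1$, since $\xi\notin\Z$, so this span has dimension three. It therefore contains some $v'\neq0$ with mean zero on both hemispheres $\Omega_0$ and $\Omega_1$.

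The first nonzero Neumann eigenvalue of a hemisphere is $2$, with eigenfunctions $\nu_1,\nu_2$. Thus $v'$ is a combination of $\nu_1$ and $\nu_2$ on each $\Omega_l$. By continuity the coefficients do not depend on $l$. Then $v'$ is periodic, which is a contradiction.

So $J$ is invertible on quasiperiodic functions. The inverse is smooth in $\xi$ and, locally uniformly in $\xi$, is bounded in spaces with a small exponential weight in $|y'|$.

\emph{Step 2: Reduction to periodic fields.}
Take $\phi\in C_c^\infty(\tilde\Sigma_\alpha)$ and a smooth function $\tau$ on $\R/\Z$ vanishing near $0$. Solve $J\psi_\xi=\sum_le^{-2\pi il\xi}\phi\circ T^l$. The function $\psi=\int\tau(\xi)\psi_\xi\,d\xi$ decreases rapidly in all directions, so
\[
0=\int wJ\psi=\sum_l\hat\tau(l)\int w\,(\phi\circ T^l).
\]
The Fourier transform of the sequence $\int w\,(\phi\circ T^l)$ is thus supported at $0$. The sequence is $O(|l|)$, so it is affine. As $\phi$ is arbitrary, $w_1=w\circ T-w$ is periodic.

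Since $w_1=\lim_l l^{-1}w\circ T^l$, we have $|w_1|\le Ce^{-c|y'|}$. A periodic Jacobi field of sublinear growth extends across the four punctures, and so has the form $a\cdot\nu$. Hence $w_1=2\pi b\,\nu_3$. The field $w-b\,y\cdot\nu$ is periodic, and it has sublinear growth because $y'\cdot\nu$ is bounded. It therefore equals $a\cdot\nu$.
\end{proof}

For a Jacobi field $w$ of polynomial growth, the vector field $\nu_3\nabla w-w\nabla\nu_3$ is divergence free and decays on the wings. Let $\Phi(w)$ be its flux through a cross section $\{y_3=\mathrm{const}\}$.

\begin{lemma}\label{lem:flux}
We have $\Phi(a\cdot\nu)=0$ and $\Phi(y\cdot\nu)=-I(\alpha)/\pi$.
\end{lemma}

\begin{proof}
The first statement follows from the symmetry $y'\mapsto-y'$. For the second, write $y\cdot\nu=y_3\nu_3+w'$ with $w'=y'\cdot\nu$, and let $V=\nabla y_3$. We average over a period and use $\operatorname{div}V=0$ to get
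\[
2\pi\Phi(y\cdot\nu)=\int_{\Sigma_\alpha}\nu_3^2|V|^2+2\nu_3\ip{\nabla w'}V .
\]
Now $\ip{\nabla w'}V=-\nu_3|V|^2+\ip{\nabla\nu_3}{y'}$ and $\operatorname{div}_\Sigma y'=2-|V|^2$. An integration by parts shows that the right side is $-2I(\alpha)$.
\end{proof}

\section{Finding approximate solutions}\label{sec:approx}

Put $\eps=1/m$ and $q_j=m_j/m\in[1,Q]$. Everything below is uniform in the $q_j$.

\subsection{The ansatz}
Near $\Gamma_j$ we use Fermi coordinates $(x,s)$, $x\in\R^2$, in a frame for which the sheets are tangent to $e=(\cos\alpha(s),\pm\sin\alpha(s))$. The frame closes up to a sign. This sign plays no role, since \eqref{eq:scherk} is invariant under $y'\mapsto-y'$. With $x=re+hn$, each sheet is a graph $h=h_0(r,s)$, where $h_0=O(r^2)$.

The unknowns are formal power series
\[
U=\sum_{i\ge1}\eps^iU_i,\quad u=\sum_{i\ge1}\eps^iu_i,\quad \omega=\sum_{i\ge0}\eps^i\omega_i,\quad c=\sum_{i\ge0}\eps^ic_i .
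\]
Here $U_i$ is piecewise smooth on $S$, $u_i(\cdot,s)\in\Cl$ is defined on $\Sigma_{\alpha(s)}$, $\omega_i(s)\in\R$ and $c_i(s)\in\R^2$. We require $\omega_0>0$ and
\begin{equation}\label{eq:quant}
\int_{\Gamma_j}\omega\,ds=2\pi q_j .
\end{equation}

The \emph{outer surface} is the graph of $U$ over $S\setminus\Gamma$. Near $\Gamma$, each of its wings has the form $h=\sum_{i\geq 0}\eps^ih_i(r,s)$. For $i\geq1$, $h_i$ is $U_i$ times a nonvanishing smooth function on the sheet, plus an expression in $U_1,\dots,U_{i-1}$.

The \emph{inner surface} with phase $\theta\in\R/2\pi\Z$ is the set of $(x,s)$ for which the point
\begin{equation}\label{eq:y}
y=\Bigl(\omega(s)\bigl(x/\eps-c(s)\bigr),\ \theta+\eps^{-1}\int_0^s\omega\Bigr)
\end{equation}
lies on the normal graph of $u(\cdot,s)$ over $\Sigma_{\alpha(s)}$. By \eqref{eq:quant} it closes up after $m_j$ periods.

We regard the mean curvature of the inner surface as a function of $s$ and of the point of $\Sigma_{\alpha(s)}$. In the chain rule for $(\eps/\omega)H$, each derivative in $s$ comes with a factor $\eps$. At $\eps=0$ one obtains the Euclidean mean curvature of the graph of $u$. Therefore
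\begin{equation}\label{eq:Hi}
\frac\eps\omega H=\sum_{i\ge1}\eps^iH_i,\qquad H_i=-Ju_i+F_i ,
\end{equation}
where $F_i\in\Cl$ depends only on the coefficients of $u,\omega,c$ of index less than $i$.

We need to know how $F_i$ depends on $c_{i-1}$. Near a given cross section, use $y$ as coordinates on $N$. In these coordinates the inner surface does not involve $c$. To first order in $\eps$, the metric $(\omega/\eps)^2g$ involves $c$ only through a constant symmetric tensor which is linear in $(c,c')$. Modulo multiples of the identity, every such tensor is the deformation tensor of a vector field $By'$, with $B$ a $3\times2$ matrix. Hence
\begin{equation}\label{eq:Fc}
F_i=F_i|_{c_{i-1}=0}+J(By'\cdot\nu),
\end{equation}
with $B$ linear in $(c_{i-1},c_{i-1}')$. The function $By'\cdot\nu$ belongs to $\Cl$ and has equal slopes on opposite wings.

\subsection{The conservation law}
The inner surfaces for all phases form a three-manifold of points $(x,s,\theta)$. On it consider the two-form $\Omega=\mathrm{vol}_g(\nu,\cdot,\cdot)$, where $\nu$ is the normal of the surface with phase $\theta$. Let $z$ be the normal velocity of the surfaces with respect to $\theta$. Evaluating $d\Omega$ on two tangent vectors and a normal lift of $\pd_\theta$, we find
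\[
d\Omega=Hz\,d\theta\wedge dA .
\]

A slice $\{s=\mathrm{const}\}$ of the three-manifold is a copy of $\Sigma_{\alpha(s)}$. On it, $\Omega$ equals $(\eps/\omega)^2(\nu_3^2+O(\eps))$ times the area form. Let $\eps^2P(s)$ be the integral of $\Omega$ over the slice. Then
\begin{equation}\label{eq:P}
P=\sum_{i\geq0}\eps^iP_i=\omega^{-2}I(\alpha)+O(\eps).
\end{equation}
The coefficient $P_i$ involves $u$ and $\omega$ up to index $i$, and $c$ up to index $i-1$.

We also have $z=-(\eps/\omega)(\nu_3+O(\eps))$. Stokes' theorem between two slices gives
\begin{equation}\label{eq:noether}
\eps P'=\pm\,\omega^{-1}\int_{\Sigma_{\alpha(s)}}\Bigl(\sum_i\eps^iH_i\Bigr)\bigl(\nu_3+O(\eps)\bigr).
\end{equation}
These are identities of formal series. To justify them, truncate the series and restrict to $|y'|\le\Lambda$, where $\Lambda=\log^2m$. The surfaces are independent of $\theta$ on the wings up to exponentially decaying terms. So all the integrands decay exponentially, and the lateral boundary terms are $O(\eps^\infty)$.

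\subsection{The formal solution}
Write a wing of the inner surface as a graph $\eta=\eta(R,y_3,s)$, and discard the decaying terms. This leaves a series $\eta^{\rm in}(R,s)$ whose coefficients are polynomials in $R$. By Taylor expansion, the corresponding outer wing gives a series of the same kind,
\[
\eta^{\rm out}(R,s)=\omega\Bigl(\eps^{-1}h\bigl(\eps c\cdot e+\eps R/\omega,\,s\bigr)-c\cdot n\Bigr).
\]

\begin{proposition}\label{prop:formal}
There are series $U,u,\omega,c$ satisfying \eqref{eq:quant} such that the inner surface has $H=0$, the outer surface has $H\in\K$, and $\eta^{\rm in}=\eta^{\rm out}$ on every wing, all to every order in $\eps$. Moreover $\omega_0$ is a constant multiple of $\sqrt{I(\alpha)}$ on each $\Gamma_j$.
\end{proposition}

\begin{proof}
If the first two conditions hold, then $\eta^{\rm in}$ and $\eta^{\rm out}$ both solve the minimal surface equation for wings that are independent of $y_3$. Their leading coefficients are constant in $R$. At order $i$, the equation expresses $\pd_R^2\eta_i$ in terms of earlier coefficients. It is therefore enough to match values and first derivatives at $R=0$.

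At stage $i\ge1$ we choose $\omega_{i-1}$, $U_i$, $c_{i-1}$ and $u_i$, in this order. We achieve both equations at order $i$, and we match values at order $i-1$ and derivatives at order $i$.

\emph{Step 1: The frequency.}
We choose $\omega_{i-1}$ so that $P_{i-1}$ is constant on each $\Gamma_j$. For $i=1$ this says that $\omega_0$ is a multiple of $\sqrt{I}$. For $i>1$, by \eqref{eq:P}, it says that $-2I\omega_0^{-3}\omega_{i-1}$ plus a known function is constant. In both cases \eqref{eq:quant} fixes the constant.

Since $H_1,\dots,H_{i-1}$ vanish, \eqref{eq:noether} now gives $\int F_i\nu_3=0$. Let $u_i^0$ solve $Ju_i^0=F_i|_{c_{i-1}=0}$, by Lemma \ref{lem:inner}. By \eqref{eq:Fc}, for any $c_{i-1}$ and any tilt, the function
\[
u_i=u_i^0+By'\cdot\nu+\text{tilt}
\]
gives $H_i=0$. The difference of its slopes on opposite wings depends on neither choice.

\emph{Step 2: The outer correction.}
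Since $\pd_rh_0(0,s)=0$, the matching conditions on a pair of opposite wings read
\begin{align*}
h_i^\pm(0,s)-c_{i-1}\cdot n&=\text{known},\\
\pd_rh_i^\pm(0,s)+(c_{i-1}\cdot e)\,\pd_r^2h_0(0,s)-\operatorname{slope}_\pm(u_i)&=\text{known}.
\end{align*}
Subtract the conditions for the two signs. The function $h_0$ is smooth across $\Gamma$, so $c_{i-1}$ drops out, and the jumps of $U_i$ and of its conormal derivative are prescribed. The outer equation at order $i$ says that $JU_i$ is known modulo $\K$. Lemma \ref{lem:outer} provides $U_i$.

\emph{Step 3: Position and tilt.}
The remaining conditions on the values determine $c_{i-1}\cdot n$ for both sheets, and hence $c_{i-1}$. The remaining conditions on the derivatives then determine the tilt.
\end{proof}

\subsection{The approximate surfaces}
Truncate the series at a high order. In the region $\eps\Lambda\le|r|\le2\eps\Lambda$, interpolate between the inner and outer graphs with a cutoff function. For large $m$ this gives a smooth family of embedded surfaces $M_\theta$, where $\theta=(\theta_1,\dots,\theta_k)$ ranges over a torus. They have the topology and the limits described in Theorem \ref{thm:main}. The part of $M_\theta$ over the support of $\beta$ is a graph independent of $\theta$, and we use it to regard $\K$ as a space of functions on $M_\theta$.

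Let $Z_j$ be $m$ times the normal velocity with respect to $\theta_j$. It is supported within distance $C\eps\Lambda$ of $\Gamma_j$. Powers of $\Lambda$ are smaller than any power of $m$, and $e^{-\Lambda/2}=O(m^{-\infty})$. So for any given $D$ we can truncate at an order high enough that, for some $\lambda\in\K$ independent of $\theta$,
\begin{equation}\label{eq:error}
\|H-\lambda\|_0+\|\pd_\theta H\|_0+\|JZ_j\|_0\le m^{-D}.
\end{equation}
The bound on $JZ_j$ comes from differentiating $H$ in $\theta_j$. We may assume the same bound for $\nabla(H-\lambda)$.

Now measure lengths in the metric $m^2g$. Let $\rho$ be the distance to $\Gamma$, and write $Z=Z_j$ near $\Gamma_j$. The construction gives the following two facts, with $\kappa>0$ a fixed constant.
\begin{enumerate}
\item[(i)] $|A|\le C(e^{-\kappa\rho}+m^{-1})$ and $|Z|+|\nabla Z|\le Ce^{-\kappa\rho}$ near $\Gamma$.
\item[(ii)] Where $\rho\le C\Lambda$ and $y_3$ ranges over a bounded interval, the surface, the metric and $Z$ agree with $\tilde\Sigma_\alpha$, $\omega_0^{-2}dy^2$ and $-\nu_3/\omega_0$, up to errors $O(m^{-1}\Lambda^C)$ in $C^3$.
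\end{enumerate}

\section{The Linear Operator on $M_\theta$}\label{sec:linear}

Write $M=M_\theta$. From now on $p$ denotes various exponents that do not depend on $D$, and $D$ is taken large.

\begin{proposition}\label{prop:linear}
For large $m$ and every $E$, there are unique $t\in\R^k$, $\lambda\in\K$ and $u$ orthogonal to $\K$ and to all $Z_j$, such that
\[
Ju=E+\lambda+\sum t_jZ_j .
\]
They satisfy $\|u\|_2+|\lambda|+|t|\le m^p\|E\|_0$.
\end{proposition}

The main step is the case $t=0$. To state it we separate the sliding of the handles from the rest of $u$. Use the metric $m^2g$, whose Jacobi operator is $\tilde J=m^{-2}J$, and put $\sigma=ms$. Fix a bump function $\varphi\ge0$ of integral one and define
\[
f(\sigma_0)=\frac{\int_MuZ\,\varphi(\sigma-\sigma_0)}{\int_MZ^2\,\varphi(\sigma-\sigma_0)},\qquad v=u-fZ .
\]
In a tube $\{\rho\le\delta m\}$ disjoint from the support of $\beta$, let $\mathbf n=(\mathbf n_1,\mathbf n_2)$ be the normal components of the fields $m^{-1}\pd_{x_1},m^{-1}\pd_{x_2}$. Fix $R_0$ so large that each ball $B_{R_0}(\mathbf p)$, $\mathbf p\in\Gamma$, contains pieces of all four wings. Let $M_0$ be the part of $M$ corresponding to $S_0$, and set
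\[
[u]=\sup|f'|+m^{-1/2}\sup_{M_0}|v|+\sup_{\substack{\mathbf p\in\Gamma\\ R_0\le R\le\delta m}}R^{-1/2}\min_{a\in\R^2}\ \sup_{B_R(\mathbf p)}|v-a\cdot\mathbf n| .
\]

\begin{lemma}\label{lem:apriori}
For large $m$, if $u$ is orthogonal to $\K$ and to all $Z_j$, and $Ju=E+\lambda$ with $\lambda\in\K$, then $[u]\le m\|E\|_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $m\to\infty$ with $[u]=1$ and $\|E\|_0\le1/m$. In the tube we then have $\tilde Ju=O(m^{-3})$. Since $u\perp Z_j$, we have $|f|\le Cm$. We pass to subsequences freely.

Let $a(\mathbf p,R)$ attain the minimum in the definition of $[u]$. Comparing dyadic radii gives
\begin{equation}\label{eq:campanato}
|a(\mathbf p,R)|\le Cm^{1/2},\qquad |v-a(\mathbf p,R)\cdot\mathbf n|\le C(R+d)^{1/2}
\end{equation}
on $B_{\delta m}(\mathbf p)$, where $d$ is the distance to $\mathbf p$.

For an ambient vector field $Y$ in the tube, a direct computation gives
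\begin{equation}\label{eq:JY}
\tilde J\ip Y\nu=2\ip A{\nabla Y}+O\bigl(|\nabla^2Y|+m^{-2}|\nabla Y|+m^{-2}|Y|\bigr).
\end{equation}
In particular $\tilde J\mathbf n=O(m^{-1}e^{-\kappa\rho}+m^{-2})$.

We will use the following cancellation several times. On Scherk's surface, $\nu_1,\nu_2$ are odd and $\nu_3$ is even under $y'\mapsto-y'$. By (ii), if $\psi(\sigma)$ is bounded in $C^1$ and supported in a bounded interval, then
\begin{equation}\label{eq:odd}
\Bigl|\int\psi\,Z\mathbf n\Bigr|+\Bigl|\int\psi\,\ip{Z\nabla\mathbf n-\mathbf n\nabla Z}{\nabla\sigma}\Bigr|\le Cm^{-3/4}.
\end{equation}

\emph{Step 1: The scale of the handles.}
Take any sequence $\mathbf p\in\Gamma_j$, and let
\[
w=u-f(\mathbf p)Z-a(\mathbf p,R_0)\cdot\mathbf n .
\]
By \eqref{eq:campanato}, $|w|\le C(1+d)^{1/2}+Cd\,e^{-\kappa\rho}$. By \eqref{eq:error} and \eqref{eq:JY}, $\tilde Jw\to0$ locally. So $w$ converges locally in $C^1$ to a Jacobi field on Scherk's surface. By Lemma \ref{lem:liouville} the limit is $a\cdot\nu+b\,y\cdot\nu$.

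By \eqref{eq:odd}, the average that defines $f$, when applied to $w$, gives $f-f(\mathbf p)+O(m^{-1/4})$, locally in $C^2$. Hence $f''$ is bounded, and $f-f(\mathbf p)$ converges locally in $C^1$ to a function $f_\infty$. Since $(y\cdot\nu)\circ T=y\cdot\nu+2\pi\nu_3$, the increment of $f_\infty$ over each period is the same nonzero multiple of $b$.

Now consider the Wronskian
\[
\mathcal W(\sigma_0)=\int\varphi(\sigma-\sigma_0)\ip{Z\nabla u-u\nabla Z}{\nabla\sigma}.
\]
Its oscillation along $\Gamma_j$ is at most $\int|Z\tilde Ju-u\tilde JZ|$, which tends to zero. By \eqref{eq:odd}, replacing $u$ by $w$ changes $\mathcal W(\mathbf p)$ by $O(m^{-1/4})$. By Lemma \ref{lem:flux}, $\mathcal W(\mathbf p)$ therefore tends to a nonzero multiple of $b$.

Apply this first at a maximum point of $f$ on the closed curve $\Gamma_j$. There $f_\infty\le0$, which forces $b=0$. So $\mathcal W\to0$ uniformly on $\Gamma_j$, and hence $b=0$ for every sequence $\mathbf p$. Then $f_\infty$ is constant. We conclude that $\sup|f'|\to0$ and that, for each fixed $R$,
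\begin{equation}\label{eq:step1}
\sup_{\mathbf p}\ \min_a\ \sup_{B_R(\mathbf p)}|v-a\cdot\mathbf n|\to0 .
\end{equation}

\emph{Step 2: Larger scales.}
Let $R\to\infty$, with either $R/m\to0$ or $R=m$. In the first case take any $\mathbf p\in\Gamma$ and put $a=a(\mathbf p,R)$. In the second put $a=0$. Set
\[
\bar v=R^{-1/2}(v-a\cdot\mathbf n),
\]
and divide lengths by $R$. Then $M$ converges to a limit $S_\infty$, which is a pair of crossing planes in the first case and is $S$ in the second.

The functions $\bar v$ are locally bounded, by \eqref{eq:campanato} and, on the ends, by \eqref{eq:schauder}. In the second case the equation on the support of $\beta$ shows that $m^{-1/2}\lambda$ is bounded. Also $\tilde J(fZ)=O(e^{-\kappa\rho}+m^{1-D})$. So, away from the double curves, $\bar v\nu$ converges locally uniformly to a normal field $V$. It satisfies $JV=0$ in the first case and $JV\in\K$ in the second.

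We claim that on each sheet $V$ solves the equation across the double curves. Let $Y=m^{-1}(Y_1\pd_{x_1}+Y_2\pd_{x_2})$, where $Y_1,Y_2$ are fixed smooth functions of the rescaled coordinates, with compact support in the tube. Put $\zeta=\ip Y\nu$. Then
\[
\int\bar v\,\tilde J\zeta=R^{-1/2}\int\zeta\bigl(\tilde Ju-a\cdot\tilde J\mathbf n-\tilde J(fZ)\bigr).
\]
The first term on the right tends to zero. The second is $O((R/m)^{1/2})$ in the first case and vanishes in the second. For the third,
\[
\int\zeta\,\tilde J(fZ)=\int\zeta f\,\tilde JZ-\int f'\ip{Z\nabla\zeta-\zeta\nabla Z}{\nabla\sigma}.
\]
Freeze $Y_1,Y_2$ on unit intervals of $\sigma$ and use \eqref{eq:odd}. This shows that the last integral is $O(1+Rm^{-3/4})=o(R^{1/2})$. Hence $\int\bar v\,\tilde J\zeta\to0$.

We now compute the same limit directly. By \eqref{eq:JY}, $|\tilde J\zeta|\le C(R^{-1}e^{-\kappa\rho}+R^{-2})$. So the region $R_1<\rho<\gamma R$ contributes $O(e^{-\kappa R_1}+\gamma)$. The region $\rho<R_1$ consists of $O(R)$ periods, and contributes $2\int\bar v\ip A{\nabla Y}+o(1)$.

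On each of these periods, $R\nabla Y$ is constant up to $o(1)$. By \eqref{eq:step1}, $\bar v=a'\cdot\nu+o(1)$ there, with $a'$ bounded. The tensor $(a'\cdot\nu)A$ is odd under the symmetry $y\mapsto-y$, so its integral over a period vanishes. We may take the truncated periods to be symmetric as well, so this region contributes $o(1)$. Letting $R_1\to\infty$ and $\gamma\to0$, we obtain
\[
\int_{S_\infty}\ip V{JY^\perp}=0 .
\]
By transversality, $Y^\perp$ can be any smooth normal field on one sheet and zero on the other. This proves the claim.

In the first case, $V$ is harmonic on both planes and grows at most like $d^{1/2}$. It is therefore constant on each plane, and so is the limit of $(a''\cdot\mathbf n)\nu$ for some $a''\in\R^2$. In the second case $JV\in\K$ and $V\perp\K$, so $V=0$; we put $a''=0$.

The convergence of $\bar v-a''\cdot\mathbf n$ to zero is uniform up to $\Gamma$ on bounded sets. Indeed, on a ball of radius $\gamma R$ centered on $\Gamma$, the function $\bar v$ is within $\gamma^{1/2}$ of some $a'\cdot\mathbf n$. Evaluating on two sheets at distance $\gamma R/2$ from $\Gamma$ gives $|a'-a''|\le C\gamma^{1/2}+o(1)$.

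\emph{Step 3: Conclusion.}
Step 1 shows that the first term of $[u]$ tends to zero, and the case $R=m$ of Step 2 shows that the second does. For the third term, use \eqref{eq:step1} if $R$ stays bounded, Step 2 if $R\to\infty$ and $R/m\to0$, and the second term if $R$ is comparable to $m$. Thus $[u]\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Pairing the equation with $Z_j$ and using \eqref{eq:error} gives $|t|\le m^p(\|E\|_0+m^{-D}\|u\|_2)$. Apply Lemma \ref{lem:apriori} with $E+\sum t_jZ_j$ in place of $E$. Since $\sup_{M_0}|u|\le Cm[u]$, Schauder estimates give
\[
\|u\|_2+|\lambda|\le m^p(\|E\|_0+|t|).
\]
For large $D$ these two inequalities yield the stated bound. The problem is Fredholm of index zero, so it is uniquely solvable.
\end{proof}

\section{A Solution to the Equation $H=0$}\label{sec:solution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
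The surfaces $M_\theta$ have bounded geometry at scale $1/m$. So on the ball $\|u\|_2\le m^{-p}$, the mean curvature of the graph of $u$ has first and second derivatives in $(u,\theta)$ bounded by a fixed power of $m$. Here we identify nearby surfaces $M_\theta$ by means of \eqref{eq:y}.

Take $D$ large. By \eqref{eq:error}, Proposition \ref{prop:linear} and the contraction mapping theorem, there is a unique small $u_\theta$, orthogonal to $\K$ and to all $Z_j$, whose graph $M'_\theta$ satisfies
\[
H=\lambda_\theta+\sum t_j(\theta)Z_j,\qquad\lambda_\theta\in\K .
\]
It depends smoothly on $\theta$, and differentiating the equation gives
\begin{equation}\label{eq:small}
\|u_\theta\|_2+\|\pd_\theta u_\theta\|_2\le m^{p-D}.
\end{equation}

The area of $M'_\theta$ for the metric $g$ is finite and is a $C^1$ function on the torus. Choose $\theta$ at a minimum. The normal velocity of $M'_\theta$ with respect to $\theta_j$ is $Z_j/m+O(m^{p-D})$ on the support of $H$, and it is orthogonal to $H$. The supports of the $Z_j$ and of $\beta$ are disjoint, so
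\[
|t|\le m^{p-D}(|t|+|\lambda_\theta|).
\]

Killing fields preserve area, so $\int H\ip K\nu=0$ for every Killing field $K$. Take $K$ with $\lambda_\theta=\beta\ip K\nu$ on $S$ and $|K|\le C|\lambda_\theta|$ in the space of Killing fields. This gives $|\lambda_\theta|\le C|t|$. Hence $t=0$ and $\lambda_\theta=0$, and $M'_\theta$ is minimal.

It is embedded by \eqref{eq:small}. On the ends, parabolic regularity shows that it is smoothly asymptotic to a cone. Its period at $s$ is $(1+o(1))2\pi\eps/\omega_0(s)$, which by Proposition \ref{prop:formal} and \eqref{eq:quant} is the stated value.
\end{proof}

By \eqref{eq:small}, Proposition \ref{prop:linear} remains true for the linearization at $u_\theta$. This has the following consequence.

\begin{corollary}\label{cor:nullity}
The space of Jacobi fields on the surface of Theorem \ref{thm:main}, of linear growth in case {\rm(B)}, has dimension at most $k+\dim\K$.
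\end{corollary}

\section{Applications}

\subsection{Self-similar surfaces without rotational symmetry}
Let $\Pi$ be the horizontal plane through the origin and $\Sph$ the sphere of radius $\sqrt2$. The Jacobi fields of linear growth on $\Pi$ are the linear functions, which come from rotations. On $\Sph$ the Jacobi operator is a multiple of $\Delta_{S^2}+4$, which has no kernel.

So Theorem \ref{thm:main} applies to $\Pi\cup\Sph$, with $k=1$, $m_1=m$ and $\dim\K=2$. It gives a surface $M^m$ of genus $m-1$ with one end. This is not a surface of revolution, so rotations give three independent Jacobi fields on it. By Corollary \ref{cor:nullity} there are no others. Since $\Sph$ is invariant under rotations, the union $M^m\cup\Sph$ is nondegenerate.

\begin{lemma}\label{lem:transverse}
For large $m$, $M^m$ meets $\Sph$ transversally. The intersection consists of two curves $\Gamma_1,\Gamma_2$, close to fixed circles of latitude in the two open hemispheres, and of at least one curve close to the equator.
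\end{lemma}

\begin{proof}
\emph{Step 1: The formal solution.}
Both $\Pi$ and $\Sph$ are totally geodesic for $g$, and $\alpha=\pi/4$. In Fermi coordinates about the equator they are coordinate planes, and $g=\delta+O(|x|^2)$. Let $(R,\eta)$ be the coordinates along $\Sph$ and normal to it. Scherk's surface becomes $\sinh R\,\sinh\eta=\cos y_3$.

We make the formal solution invariant under rotations about the vertical axis, and under reflection in $\Pi$ combined with a shift by half a period. For this it suffices to choose $\beta$ invariant and to average each $u_i^0$. Then $U=0$ on $\Pi$, and $U$ is even and rotationally invariant on $\Sph$. The multipliers in $\K$ vanish, since $\K$ has no invariant element other than $0$. At the first stage $F_1=0$ and $b_\pm=0$, so $U_1$, $c_0$ and $u_1$ vanish.

The first nonzero coefficient $U_i$ is a Jacobi field on the upper hemisphere. It is thus a multiple of the rotationally invariant solution $W$ of $(\Delta_{S^2}+4)W=0$ with $W=1$ at the pole. The first two rotationally invariant Dirichlet eigenvalues of the hemisphere are $2$ and $12$. So $W$ is nonzero on the equator and has exactly one circle of zeros in the hemisphere, and these zeros are simple.

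\emph{Step 2: $U_2$ or $U_3$ is nonzero.}
On any solution of \eqref{eq:shrinker}, the tangential part of $X/|X|^2$ has divergence $(2-|X|^2)|X^\perp|^2/|X|^4$. We integrate this over $M^m\cap\{1<|X|<2\}$. Near the boundary the surface is planar up to $O(m^{p-D})$, so the two boundary terms cancel to that order. Put $\ell=\log(|X|/\sqrt2)$, and let $\vartheta$ be the angle between the normal and $X$. We get
\begin{equation}\label{eq:identity}
\int(e^{2\ell}-1)\cos^2\vartheta\ |X|^{-2}dA=O(m^{p-D}),
\end{equation}
where $dA$ is Euclidean area.

Suppose $U_2=U_3=0$. Then $c_1=0$, and the part of the surface outside the inner region contributes $O(\eps^4)$. In the inner region, the surface agrees in the coordinates $y$ with Scherk's surface up to $O(\eps^2\Lambda^C)$. The conformal factor of $g$ with respect to $|X|^{-2}\delta$ is critical at $\ell=0$. Hence, up to a constant factor, $|X|^{-2}\delta$ is also Euclidean to order $O(|x|^2)$ in Fermi coordinates, and $\ell$ is a constant multiple of $\eps\eta$ up to $O(\eps^3\Lambda^C)$.

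Expand $e^{2\ell}-1=2\ell+2\ell^2+O(\ell^3)$. Scherk's surface is invariant under $(\eta,y_3)\mapsto(-\eta,y_3+\pi)$, so the linear term contributes $O(\eps^4\Lambda^C)$ to \eqref{eq:identity}. So does the cubic term. The quadratic term is nonnegative, and the $m$ periods contribute at least a constant times $m\eps^4=\eps^3$. This contradicts \eqref{eq:identity}.

\emph{Step 3: Transversality.}
Let $i\in\{2,3\}$ be the first index with $U_i\ne0$. Away from the equator, the height of $M^m$ over $\Sph$ is $\eps^i(U_i+o(1))$ in $C^1$. This gives the transverse curves $\Gamma_1,\Gamma_2$. Where $y'$ is bounded, Scherk's surface meets $\{\eta=0\}$ transversally, along the lines $\cos y_3=0$.

In the remaining region, $|R|$ is large and $|U_i|$ is bounded below. Up to a negligible error the height there is
\[
\frac\eps\omega\Bigl(\frac{\cos y_3}{\sinh R}+O\bigl(e^{-2|R|}+\eps^2e^{-3|R|/4}\bigr)\Bigr)+\eps^i\bigl(U_i+O(\eps)\bigr),
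\]
and this may be differentiated in $(R,y_3)$. At a zero of the height, $e^{-|R|}$ must be at least a constant times $\eps^{i-1}\geq\eps^2$. The gradient of $\cos y_3/\sinh R$ has length at least $1/|\sinh R|$, so at such a point it dominates the gradients of all the other terms. The zero is therefore transverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Fix a large $m$ and apply Theorem \ref{thm:main} to $M^m\cup\Sph$. We insert $m_1$ and $m_2$ periods along $\Gamma_1$ and $\Gamma_2$, with $m_1<m_2$ coprime, and a comparable number along each remaining curve. The result $M'$ is connected, has one conical end, and has genus $\mathsf g=m-2+\sum m_j$. For each large $\mathsf g$ there are at least $c\,\mathsf g^2$ admissible pairs $(m_1,m_2)$. The entropy of a self-similar surface is its normalized Gaussian area. For $M'$ this is close to $1+8/e<4$.

An isometry between two of these surfaces fixes the origin, since otherwise they would be invariant under a line of translations. For large $\mathsf g$ it is close to an element of the symmetry group of $M^m\cup\Sph$. This group is finite and permutes $\Gamma_1,\Gamma_2$. The part of $M'$ in a tube about $\Gamma_j$ has Euler characteristic $-2m_j$. So different pairs $(m_1,m_2)$ give noncongruent surfaces, and no symmetry of $M'$ exchanges the two tubes.

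Suppose that, along a sequence $\mathsf g\to\infty$, a nontrivial rotation preserves $M'$. All its powers are close to the finite group above, so its order is bounded. We may assume that the order is a fixed prime $\mathsf p$ and that the rotations converge. The limit preserves $\Gamma_1$, so its axis passes through the barycenter of $\Gamma_1$ and is nearly vertical.

The rotation therefore acts freely on the part of $M'$ in an invariant tube about $\Gamma_j$, for $j=1,2$. It preserves the orientation and each of the four boundary circles. The quotient is orientable with four boundary circles, so its Euler characteristic $-2m_j/\mathsf p$ is even. Thus $\mathsf p$ divides $m_1$ and $m_2$, which is impossible.
\end{proof}

\subsection{Generic metrics}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
By theorems of White \cite{W1,W2}, for a residual set of metrics no closed embedded minimal surface has a nonzero Jacobi field, and any two distinct connected ones are transverse. So Theorem \ref{thm:main} applies to any two connected ones that are distinct and intersect, and it produces a connected surface.

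For (1), list the $S_i$ with their multiplicities, in such a way that each entry after the first crosses an earlier one. Desingularize the union of the first two entries, then the union of the result with the third entry, and so on. At each stage take so many handles that the new surface differs from all the $S_i$ and is as close as we wish to the sum of the two surfaces it replaces.

We must check that the current surface meets the next entry. Near any point of a union $S$, the surface of Theorem \ref{thm:main} contains a connected piece that is Hausdorff close to a neighborhood of that point in $S$. So, for large $m$, it meets each $S_i$ that crosses one of the two surfaces forming $S$. By induction, the current surface meets every $S_i$ that crosses an entry already used. This proves (1).

For (2), the main theorem of \cite{MNS} states that for a residual set of metrics there are connected closed embedded minimal surfaces $S_1,S_2,\dots$, possibly with repetitions, such that for all $f\in C^0(N)$
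\[
\frac{\sum_{i\le l}\int_{S_i}f}{\sum_{i\le l}|S_i|}\longrightarrow\frac1{|N|}\int_Nf .
\]
For large $l$, at least two of $S_1,\dots,S_l$ are distinct. When the Ricci curvature is positive, any two of them intersect \cite{Fr}. By (1), $S_1+\dots+S_l$ is then a limit of connected embedded minimal surfaces, and a diagonal sequence proves (2).
\end{proof}

\section{Remarks}

\begin{remark}
The symmetry group of each surface in Theorem \ref{thm:asym} has order at most two. We do not exclude one remaining reflection. The phases are selected by a function whose oscillation is smaller than every power of $1/m$, and its critical points might all be symmetric.
\end{remark}

\begin{remark}
In a fixed metric, Theorem \ref{thm:main} does not cover triple points, tangencies, noncompact curves of intersection or cylindrical ends. In particular, it does not apply to the union of a plane and a cylinder considered in \cite{N1}.
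\end{remark}

\end{document}
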